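# Semistability of all finitely presented locally indicable groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

When a finitely presented group is semistable at infinity, each of its ends has a fundamental group that does not depend on a choice of base ray. Whether every finitely presented group has this property is a long-standing open problem. So is its cohomological consequence [8], that $H^2(G;\mathbb ZG)$ is free abelian. In most known cases the group has either some nonpositive curvature, as with hyperbolic groups [1, 22] and cocompactly cubulated groups [20], or a convenient subgroup, such as an infinite finitely generated normal subgroup of infinite index [15]. Both problems are surveyed in [16].

Mihalik and Tschantz [17, 18] showed that semistability is inherited by amalgamated products and HNN-extensions of finitely presented groups over finitely generated subgroups. Applying this along the Magnus hierarchy, they obtained all one-relator groups.

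Torsion-free one-relator groups are *locally indicable*: every nontrivial finitely generated subgroup maps onto $\mathbb Z$ (Brodskii and Howie, see [10]). Any nontrivial finitely presented locally indicable group is an HNN-extension of a finitely generated group [2], but there the earlier argument stops. The base group need not be finitely presented, and there is no evident reason for repeated splitting to be possible or to end.

Recall that a map is *proper* if compact sets have compact preimages. A connected locally finite complex is *semistable at infinity* if proper rays determining the same end are always properly homotopic. A finitely presented group is semistable at infinity if the universal cover of a finite presentation complex is. Our main result is the following.

**Theorem 1.** *Every finitely presented, virtually locally indicable group is semistable at infinity.*

Nothing is assumed about curvature, dimension, residual finiteness, or finite presentability of subgroups. The problem for arbitrary finitely presented groups remains open. By [8] we have a cohomological version.

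**Corollary 2.** *If $G$ is finitely presented and virtually locally indicable, then $H^2(G;\mathbb ZG)$ is free abelian.*

The proof applies to finitely generated subgroups of any one-ended finitely presented group. It therefore gives a combination theorem whose pieces need not be finitely presented.

**Theorem 3.** *Suppose a finitely presented group $G$ is generated by one-ended, finitely generated, locally indicable subgroups $S_1,\dots,S_m$, with $S_i\cap S_{i+1}\ne1$ for $i<m$. Then $G$ is one-ended and semistable at infinity.*

The groups in the next statement are locally indicable, by [3], [19] and [24] respectively.

**Corollary 4.** *A finitely presented group is semistable at infinity if it is bi-orderable (for instance, residually torsion-free nilpotent), if it is amenable and left-orderable, or if it is the fundamental group of a finite 2-complex with nonpositive immersions.*

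## 2. Outline of proofs

In §3 we turn semistability into a fixed point problem for an action in which no element of infinite order has two fixed points. The action makes sense for all subgroups, finitely presented or not. In §4 we solve the fixed point problem for free products, by Whitehead's cut vertex argument [23].

Sections 5 and 6 treat a finitely generated group $S=N\rtimes\mathbb Z$ for which the problem is solved inside $N$. As $S$ need not be finitely presented, the splitting of [2] is unavailable. We construct one whose edge group has finite rank in a suitable sense. This uses the division ring of Jaikin-Zapirain and López-Álvarez [12], Linnell's commutator argument [13], and a version for free products of Jaikin-Zapirain's $L^2$-subgroup rigidity [11]. We then unfold the splitting, in the spirit of [4, 21], and work inward from the leaves of the tree.

Section 7 supplies the induction. As in the method of Magnus, we lift a relation to an infinite cyclic cover and study finite slabs. A rank count, related to the relative rank of [6], shows that adding a level to a suitable slab poses a problem of no greater rank than the original one. When the rank is the same, surgery on free splittings (compare [9]) shows that the relation has become simpler.

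We use Bass–Serre theory and the theorems of Grushko and Stallings freely [5]. Actions on graphs have no inversions.

## 3. The action on sections

Let $G$ be one-ended and finitely presented, and let $X$ be the universal cover of a finite presentation complex, with vertex set $G$. Let $X_1\supset X_2\supset\cdots$ be connected subcomplexes with empty intersection, each containing all but finitely many cells. A proper edge path ray carries $\pi_1(X_n)$ to a subgroup $H_n\le\pi_1(X_1)$. The group $G$ is semistable at infinity if, for every such choice, the descending sequence $H_n$ is eventually constant [7, 15].

The cover of $X_1$ corresponding to $H_n$ contains a preferred lift of $X_n$. Restrict this cover to the 1-skeleton, and extend it in any way to a covering $E_n$ of the 1-skeleton of $X$. Since $X$ is simply connected, all but finitely many translates of a given loop have only closed lifts, in all the $E_n$ at once.

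Let $G$ act on $\mathbb N\times G$ on the right. A subset is *small* if it meets each $\{n\}\times G$ in a finite set, and *bounded* if its image in $G$ is finite. A *section* over $\Omega\subseteq\mathbb N\times G$ assigns to each $(n,h)\in\Omega$ a vertex of $E_n$ over $h$, which outside a small set lies in the preferred lift of $X_n$. Let $\mathcal M(\Omega)$ be the set of sections modulo agreement outside a bounded set.

For each $g\in G$ fix a word representing it. If $s$ is a section over $\Omega g$, let $(gs)(\omega)$ be the result of carrying $s(\omega g)$ back along the path with this label. This gives a bijection $\mathcal M(\Omega g)\to\mathcal M(\Omega)$ independent of the word, and $g(hs)=(gh)s$ on classes. So a subgroup $S$ acts on $\mathcal M(\Omega)$ whenever $\Omega$ is $S$-invariant.

We say that $S$ is *flat on* $\Omega$ if it fixes a point of $\mathcal M(\Omega)$. Flatness passes to subgroups, to invariant subsets, and to finite unions of invariant sets. If $S$ is flat on $\Omega g$, then $gSg^{-1}$ is flat on $\Omega$.

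**Lemma 5.** (a) *An element of infinite order fixes at most one point of $\mathcal M(\Omega)$.*

(b) *If $G$ is flat on $\mathbb N\times G$, then $H_n$ is eventually constant.*

*Proof.* (a) If $g$ fixes the classes of two sections, the set $D$ where they differ is small, and $D$ differs from $Dg$ in a bounded set. Thus $D$ meets each $\langle g\rangle$-orbit in finite intervals, and the ends of all these intervals form a bounded set. Hence $D$ is bounded.

(b) A fixed section is parallel along all edges outside a finite set independent of $n$. So for some $m$ it lifts the 1-skeleton of $X_m$ to every $E_n$, agreeing far out with the preferred lift. Hence $H_m\le H_n$ for all $n$. ∎

**Theorem 6.** *Every one-ended, finitely generated, locally indicable subgroup of $G$ is flat on $\mathbb N\times G$.*

Theorem 6 and Lemma 5(b) give Theorem 1 for one-ended locally indicable groups. In general, pass to a subgroup of finite index, write it as a free product of one-ended groups and a free group, and apply the amalgamation theorem of [17, 18]. In Theorem 3, $G$ is one-ended by Stallings' theorem, and the $S_i$ have a common fixed point by Lemma 5(a). It remains to prove Theorem 6.

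We will need one way of assembling flatness. Let $S\le G$ act on a tree $T$ with finitely many edge orbits, and let $\Omega$ be $S$-invariant. Consider the forest $\Omega\times_ST$ and its projection to $G\times_ST$. For each $e$ in a set of representatives of the edge orbits, fix finitely many finitely generated *test groups* in $S_e$.

Call a set $Y$ of edges of $\Omega\times_ST$ *flat* if, for each $e$, the test groups are flat on $\{\omega:(\omega,e)\in Y\}$. Call a set of oriented edges *terminal* if:

1. its members have the form $(\omega,e)$ for a single oriented edge $e$;
2. two members have the same projection whenever their terminal vertices do;
3. the other edges at these terminal vertices form a flat set.

**Lemma 7.** *If every terminal set is flat, then the set of all edges is flat.*

*Proof.* Call $(\omega,e)$ *good* if each test group has a section over $\omega S_e$ that is exactly invariant under a fixed finite set of its generators, and *bad* otherwise. For each $n$ only finitely many edges are bad. The good edges form a flat set, and the bad edges of any flat set have finite projection.

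The leaves of the forest of bad edges have finite projection. Otherwise, choosing leaves of one type with distinct projections would give a terminal set of bad edges with infinite projection. So all bad edges lie over a finite subforest $\Phi$ of $G\times_ST$. The edges over a terminal edge of $\Phi$ form a terminal set, hence a flat set. Delete that edge from $\Phi$ and repeat. ∎

## 4. Free splittings

From now on all groups other than $G$ are torsion-free. A *system* for $S$ is a connected graph $\Gamma$ on which $S$ acts with trivial edge stabilizers and finitely many edge orbits. A vertex is *regular* if its stabilizer is trivial, and *singular* otherwise. The *rank* is
$$k(\Gamma)=\#\{\text{edge orbits}\}-\#\{\text{regular vertex orbits}\}.$$
If $S\ne1$, then $k(\Gamma)\ge0$. Equality forces $\Gamma$ to be a tree, and $S$ either to fix a vertex or to be cyclic and act freely.

A *free splitting* is a system that is a tree. The group $S$ is *indecomposable* relative to a family of subgroups if it fixes a vertex in every free splitting in which they all do. A system is indecomposable if $S$ is so relative to its vertex stabilizers. We use Grushko's theorem in the following form.

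**Lemma 8.** *After equivariant subdivisions and slides of edges, any system $\Gamma$ collapses onto a free splitting $T$ whose vertex preimages $\Gamma_x$ are indecomposable systems. Summing over vertex orbits,*
$$k(\Gamma)=k(T)+\sum_{x\ \mathrm{singular}}k(\Gamma_x)+\sum_{x\ \mathrm{regular}}b_1(\Gamma_x).\tag{1}$$
*In particular, $k(T)<k(\Gamma)$ if $\Gamma$ contains a cycle.*

*Proof.* If $\Gamma$ is not indecomposable, map it equivariantly to a free splitting without a fixed vertex. Subdivide so that edges go to edges or vertices.

Suppose two edges have the same image edge and start in the same component of a vertex preimage. They lie in different orbits. Sliding one through this component and along the other turns it into an edge mapped to a vertex. When no such pair remains, collapsing the components gives a graph immersed in a tree, hence a tree. Formula (1) is a count of orbits. Repeat with the components over singular vertices, which have smaller rank. ∎

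We call $T$ a *Grushko tree* and its singular stabilizers the *factors*. As usual, the factors and $k(T)$ depend only on which free splittings make the vertex stabilizers of $\Gamma$ elliptic.

We also use *Whitehead moves*. Let $x$ be a vertex of a free splitting, $\varepsilon$ an edge at $x$, and $Y$ a finite nonempty set of other edges at $x$. Suppose the members of $Y\cup\{\varepsilon\}$ lie in distinct $S_x$-orbits. Pull either $Y$ or $Y\cup\{\varepsilon\}$ off $x$ along a new orbit of edges, choosing $Y$ exactly when it contains a translate of the other end of $\varepsilon$. Then $\varepsilon$ can be collapsed without changing the singular stabilizers.

**Lemma 9.** *Let $B\le G$ be finitely generated, with a free splitting $T$. Let $\Xi$ be a $B$-set with finitely many orbits and nontrivial finitely generated stabilizers, containing the singular vertices of $T$. Suppose $B$ is indecomposable relative to the $B_\xi$. Then there is a system $\Theta$ with vertex set $\Xi$ such that the following hold for all $B$-invariant $\Omega$.*

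(a) *No proper nonempty subset of $\Xi$ has finite edge boundary.*

(b) *If every $B_\xi$ is flat on $\Omega$, so is $B$.*

(c) *Let $\Omega_\xi\subseteq\Omega$ satisfy $\Omega_{g\xi}=\Omega_\xi g^{-1}$, with $\Omega_\xi=\Omega$ for the singular vertices of $T$. Suppose the sets $\Omega-\Omega_\xi$ have pairwise disjoint images in $G$, and $B_\xi$ fixes $m_\xi\in\mathcal M(\Omega_\xi)$. Then for each $e\in\Xi$, all but finitely many $B_e$-orbits of edges $[\xi,\xi']$ of $\Theta-e$ satisfy $m_\xi=m_{\xi'}$ on $\Omega-\Omega_e$.*

*Proof.* Let $T_\xi$ be the minimal $B_\xi$-subtree. The *weight* of an edge is the number of $\xi$ for which $T_\xi$ contains it. Weights are finite, and they are positive when $T$ is minimal. Keeping the singular stabilizers, choose $T$ minimal with least total weight over edge orbits. Let $W_x$ be the bipartite graph joining each edge at $x$ to the $\xi$ whose subtrees contain it. Then:

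(W) *For an edge $\varepsilon$ at $x$, the graph $W_x-\varepsilon$ is connected if $x$ is regular, and has no finite component if $x$ is singular.*

Otherwise let $Y$ be a finite component. If $x$ is singular, $W_x$ itself has no finite component, since pulling one off $x$ would create an edge of weight zero. So for $1\ne a\in B_x$ we cannot have $a\varepsilon\in Y$, as this would force $aY\subsetneq Y$. It follows that $aY\cap Y=\emptyset$. Thus in either case a Whitehead move is available. The two possible new edges have positive weights whose sum is the weight of $\varepsilon$, contradicting the choice of $T$.

Subdivide every edge once; (W) persists. A *site* is a regular vertex, or an edge with a singular endpoint. Its *clique* consists of the $\xi$ whose subtrees contain it, together with the singular endpoint in the second case. Give $\Theta$ one edge for each site and each pair in its clique. Add free orbits of edges joining $\xi$ to $x$ whenever $T_\xi=\{x\}$ and $\xi\ne x$. This is a system.

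For a subtree $Z$, let $Z^+$ consist of the sites lying in $Z$, or in a finite component of $W_x-Z$ for some singular $x\in Z$. Each such component is adjacent to an edge of $Z$. Hence $Z^+$ is finite if $Z$ is, and $T_e^+$ is finite modulo $B_e$. Adding finitely many edges to $Z$ adds only finitely many sites to $Z^+$.

Suppose finitely many pairs with $B_\xi\cap B_{\xi'}=1$ are declared *cut*, and that being uncut is an equivalence relation on the clique of every site outside $Z$. We claim that only the cliques of sites in $Z^+$ contain cut pairs.

Call a regular vertex *bad* if its clique contains a cut pair. Call a singular vertex $x$ bad if it is cut from some $\xi$ with $x\in T_\xi$. There are finitely many bad vertices, since $T_\xi\cap T_{\xi'}$ is finite for a cut pair.

Suppose $x\notin Z$ is bad and as far from $Z$ as possible, and let $\varepsilon$ point from $x$ toward $Z$. Two elements whose subtrees share any other edge at $x$ are uncut, because the far end of that edge is not bad. If $x$ is regular, this contradicts (W). If $x$ is singular, the elements cut from $x$ make up finite components of $W_x-\varepsilon$, again contradicting (W). So all bad vertices lie in $Z$. For singular $x\in Z$, the same reasoning puts the elements cut from $x$ in finite components of $W_x-Z$. This proves the claim.

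For (a), cut the adjacent pairs separated by the given subset. Any regular vertex can serve as $Z$, so nothing is cut.

For (b) and (c), let $D(\xi,\xi')$ be the set where representatives of $m_\xi$ and $m_{\xi'}$ are both defined and differ. Choose these sets for adjacent pairs so that $D(g\xi,g\xi')=D(\xi,\xi')g^{-1}$. When $B_\xi\cap B_{\xi'}\ne1$ we take the empty set, as Lemma 5 allows. Declare a pair cut *at* $\omega$ if $\omega\in D(\xi,\xi')$. Finitely many pairs are cut at each $\omega$.

At a given site, transitivity fails only for a bounded set of $\omega$, if we ignore the element $e$ with $\omega\notin\Omega_e$. So over all but finitely many cosets $hB$ we may take $Z=T_e$ in (c), and any regular vertex in (b). Over each remaining coset a finite enlargement of $Z$, independent of $n$, suffices. By the claim, $D(\xi,\xi')$ is bounded in case (b). In case (c), it meets $\Omega-\Omega_e$ in a bounded set for every edge whose site is outside $T_e^+$. ∎

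Say that $B$ is *split on* $\Omega$ if it has a free splitting whose vertex stabilizers are flat on $\Omega$.

**Corollary 10.** *A finitely generated group that is split on $\Omega$ has a free splitting whose singular stabilizers are exactly the nontrivial stabilizers of points of $\mathcal M(\Omega)$.*

*Proof.* Among free splittings with flat vertex stabilizers, choose one of least rank, and then with the most singular orbits. Suppose $c\ne1$ fixes a point of $\mathcal M(\Omega)$ but no vertex. The factors relative to the vertex stabilizers and $\langle c\rangle$ are flat by Lemma 9(b). Their Grushko tree has smaller rank, or the same rank and an additional cyclic factor. This is a contradiction. So every point stabilizer fixes a vertex, and Lemma 5 finishes the proof. ∎

## 5. Splittings over subgroups of finite rank

In this section and the next, $S=N\rtimes\langle t\rangle\le G$ is finitely generated and locally indicable, and $N\ne1$. We fix an $S$-invariant $\Omega$ on which every finitely generated subgroup of $N$ is split.

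For finitely generated $B\le N$, let $T_B$ be the tree of Corollary 10 and put $r(B)=k(T_B)$. For any nontrivial $C\le N$, let $r(C)$ be the least $r$ such that every finite subset of $C$ lies in a finitely generated $C'\le C$ with $r(C')\le r$. Call $C$ *moderate* if $r(C)<\infty$ and $C\cap B$ is finitely generated for every finitely generated $B\le N$.

Since $S$ is locally indicable, $\mathbb CS$ lies in a division subring $\mathcal D$ of the ring $\mathcal U(S)$ of operators affiliated with its von Neumann algebra [12]. The ring $\mathcal U(S)$ is the two-sided Ore localization of that algebra [14, Chapter 8]. A *space* will mean a left $\mathcal D$-vector space.

**Lemma 11.** *Let $T$ be a free splitting of $B\le S$, and let $V,V'$ be spaces. Every equivariant 1-cochain on $T$ with values in $\operatorname{Hom}_{\mathbb C}(V,V')$ is the coboundary of an equivariant 0-cochain.*

*Proof.* The space $V$ is a sum of copies of $\mathcal D$, and $V'$ is a summand of a product of copies of $\operatorname{Hom}_{\mathbb C}(\mathcal D,\mathbb C)$. By duality it suffices to show that the boundary map is injective on
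$$C_1(T)\otimes_B(\mathcal D\otimes_{\mathbb C}\mathcal D),\qquad\text{where }g(x\otimes y)=xg^{-1}\otimes gy.$$
Take a cycle, with coefficient $\sum x_i\otimes y_i$ at an orbit representative $e$. Multiply first factors on the left, and second factors on the right, by suitable non-zero-divisors. We may then assume that all operators in the cycle, and in the finitely many relations making its boundary zero, are bounded.

For a vertex $v$, let $P_v$ project $\ell^2S$ onto the closed span of those $g\in B$ for which $g^{-1}v$ is on the terminal side of $e$. Then $P_{gv}=gP_vg^{-1}$, so $v\otimes x\otimes y\mapsto xP_vy$ respects the relations. Across $e$ the operator $P_v$ jumps by the projection $P$ onto the basis vector $1$. Across the other orbit representatives it does not jump. Therefore $\sum x_iPy_i=0$. Elements of the von Neumann algebra are determined by their Fourier coefficients, so $\sum x_i\otimes y_i=0$. ∎

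Consider affine actions of $B\le N$ on spaces, with linear part given by scalar multiplication. A nontrivial element fixes exactly one point. Call such an action *admissible* if every subgroup of $B$ that is flat on $\Omega$ fixes a point.

For finitely generated $B\ne1$, admissible actions up to translation correspond to equivariant 1-cochains on $T_B$ modulo coboundaries. Those on $\mathcal D$ form a right vector space of dimension $r(B)$. Admissible actions of any subgroup of $B$ are described in the same way by its action on $T_B$.

**Lemma 12.** *Let $B\le N$ be finitely generated, and let $C$ be a point stabilizer in an admissible action of $B$.*

(a) *In some admissible action of $B$, there is a point with stabilizer $C$ whose orbit is affinely independent over $\mathbb C$.*

(b) *Every admissible action of $C$ extends to one of $B$, and $C$ is finitely generated.*

*Proof.* (a) Write the given affine space as a hyperplane in a module $\widehat V$, an extension of the trivial module $\mathbb C$ by a space $V$. Let $F^j\subseteq\widehat V^{\otimes n}$ be spanned by the tensors with at least $j$ factors in $V$. By admissibility this filtration splits over every vertex stabilizer of $T_B$.

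For $j\ge1$, the quotient $F^j/F^{j+1}$ is a sum of copies of $\mathcal D^{\otimes j}$ with the diagonal action. It embeds in a space: clearing denominators shows that $\mathcal D^{\otimes j}$ embeds in $\mathcal U(S^j)$, which is a space by the diagonal inclusion of $S$.

By Lemma 11, an extension of a submodule of a space by a space splits if it splits over the vertex stabilizers. Induction on $j$ now embeds $F^1$ in a space. This gives an admissible action into which the original one maps by $p\mapsto p^{\otimes n}$. For any $n$ distinct points, these tensor powers are linearly independent. Take the product over all $n$.

(b) Let $p\in V''$ be as in (a), and let $c$ be a $C$-equivariant cochain on $T_B$ with values in $V'$. By (a), there are $\mathbb C$-affine maps $\psi_\varepsilon:V''\to V'$, depending equivariantly on the edge $\varepsilon$, with
$$\psi_\varepsilon(gp)=g\,c(g^{-1}\varepsilon).$$
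By Lemma 11, their linear parts are the coboundary of an equivariant family of linear maps $\phi_x$. Make $\phi_x$ affine by requiring it to vanish at an equivariantly chosen fixed point of $B_x$. Then $\psi-d\phi$ is a $B$-equivariant cochain of constant maps. Evaluation at $p$ shows that it is cohomologous to $c$.

Consequently $C$ is a free product of finitely many cyclic groups and groups $C\cap B_x$. If $C\cap B_x\ne1$, then $B_x\le C$ by uniqueness of fixed points. So $C$ is finitely generated. ∎

**Proposition 13.** *The group $S$ acts on a tree with one edge orbit, vertex stabilizers in $N$, and moderate edge stabilizers.*

*Proof.* Let $V$, with cocycle $\delta:N\to V$, be the universal admissible action of $N$ with a base point. It is the quotient of $\mathcal D\otimes_{\mathbb CN}I_N$, where $I_N$ is the augmentation ideal, by the relations that make flat subgroups have fixed points. It is the direct limit of the corresponding spaces $V_B$ for finitely generated $B$. Conjugation by $t$ induces a semilinear automorphism of $V$.

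Write $S=\langle\Sigma,t\rangle$ with $\Sigma\subset N$ finite. Let $V[i,j]$ be spanned by the $\delta(t^l\Sigma t^{-l})$ with $i\le l\le j$. Its dimension depends only on $j-i$, and the successive increments are nonincreasing nonnegative integers. So for large $d$, counting dimensions gives
$$V[i,d]\cap V[0,j]=V[0,d]\qquad(i\le0,\ j\ge d).\tag{2}$$
Put $C=\delta^{-1}(V[0,d])$. This is a point stabilizer in $V/V[0,d]$, so it meets finitely generated groups in finitely generated groups.

Let $C_0=\langle t^l\Sigma t^{-l}:0\le l\le d\rangle$. For finitely generated $B\ge C_0$, let $C_B$ be the stabilizer of the base point in the quotient of $V_B$ by the span of $\delta(C_0)$. Then $C$ is the directed union of the $C_B$. By Lemma 12(b) and universality, in any admissible action of $C_B$ a point fixed by $C_0$ is fixed by $C_B$. Hence $r(C_B)\le r(C_0)$, and $C$ is moderate. Moreover, Lemma 12(a) and universality, applied at each finite stage, show that the orbit $N/C$ is affinely independent in $V/V[0,d]$.

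Put $A=\langle C,tCt^{-1}\rangle$. Form the connected graph with vertices $S/A$ in which the edge $gC$ joins $gA$ to $gt^{-1}A$. Suppose it has an embedded cycle. After translation, the cycle uses edges in $N/C$, say $h_1C,\dots,h_{2q}C$ in order. Between them it runs alternately on the two sides of this level. Put $h_0=h_{2q}$.

The vectors $\delta(h_\nu)-\delta(h_{\nu-1})$ lie alternately in $V[0,j]$ and $V[i,d]$, for some $i$ and $j$, and their sum is zero. By (2),
$$\sum_{\nu=1}^{2q}(-1)^\nu\delta(h_\nu)\in V[0,d].$$
This contradicts affine independence. So the graph is a tree. ∎

## 6. Extensions by the integers

**Proposition 14.** *If $S$ is one-ended, then $S$ is flat on $\Omega$.*

*Proof.* Among minimal $S$-trees with vertex stabilizers in $N$ and moderate edge stabilizers, choose $T$ to minimize $\sum r(S_e)$ over the edge orbits.

*Test groups.* In a moderate group $C$, choose a finitely generated $C_0\ne1$ lying in no finitely generated subgroup of $C$ of rank less than $r(C)$. Each finitely generated $C'$ with $C_0\le C'\le C$ and $r(C')=r(C)$ is indecomposable relative to $C_0$ and the singular stabilizers of $T_{C'}$. By Lemmas 9(b) and 5, $C$ is flat on any $C$-invariant subset of $\Omega$ on which $C_0$ is flat. We take these subgroups $C_0$ as test groups for $T$.

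*Vertex groups.* Fix a vertex $v$, and let $\Xi$ be the set of edges at $v$, with orbit representatives $e_j$. Since $S$ is finitely generated, $S_v$ is generated by finitely many elements and the $S_{e_j}$. Exhaust $S_v$ by finitely generated groups $B_1\le B_2\le\cdots$ meeting each $S_{e_j}$ nontrivially, each obtained from the last by adjoining elements of the $S_{e_j}$.

Consider the Grushko tree of $B_i$ relative to the $B_i\cap S_{e_j}$. Enlarging its factors by the appropriate conjugates of the $B_{i+1}\cap S_{e_j}$ gives a system for $B_{i+1}$ of the same rank. By (1), the ranks of these trees do not increase, and once they are constant each splitting extends to the next. A positive limiting rank would give a nontrivial free splitting of $S_v$ relative to its edge groups, and hence one of $S$.

So, for all large $i$, Lemma 9 applies to $B=B_i$, the tree $T_B$, and the set $\Xi_B$ consisting of the orbits $Be_j$ and the singular vertices of $T_B$.

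*Terminal sets are flat.* Let $Y$ be a terminal set of edges $(\omega,e)$, where $e$ ends at $v$. For $\xi\in\Xi$, oriented toward $v$, put $\Omega^\xi=\{\omega:(\omega,\xi)\in Y\}$. Let $\Omega'$ be the union of these sets. They have disjoint images in $G$, and $S_\xi$ fixes a point $m_\xi\in\mathcal M(\Omega'-\Omega^\xi)$. Thus Lemma 9(c) applies on $\Omega'$.

For $f\in S_ve$ and $\xi\ne f$, call $m_\xi|\Omega^f$ the *$f$-color* of $\xi$. Say that $f$ *separates* two elements if their $f$-colors differ. We establish three facts, taking $B$ large enough that $\Xi_B$ contains the elements given.

(i) *Only finitely many $f$ separate two given elements.* If $f\notin\Xi_B$, then $B$ is flat on $\Omega^fB$ by Lemma 9(b), so $f$ does not separate them. By Lemma 9(c), each edge of $\Theta$ has its ends separated by only finitely many $f\in\Xi_B$. Apply this along a path between the two elements.

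(ii) *Each $f$-color occurring in $\Xi_B$ has nontrivial stabilizer in $B_f$.* The edges of $\Theta$ that meet $f$ or join different $f$-colors fall into finitely many $B_f$-orbits. So a color class with trivial stabilizer would have finite edge boundary, contrary to Lemma 9(a).

(iii) *If $f$ separates $\xi$ from $f'$, then $f'$ does not separate $\xi$ from $f$.* By (ii) and Corollary 10, the $f$-colors are distinct vertices of a free splitting of $B_f$. Pull back a half-tree containing the color of $\xi$ but not that of $f'$. This gives a set $P\subseteq\Xi_B-f$ with finite edge boundary in $\Theta-f$. If (iii) failed, there would be a similar $P'\subseteq\Xi_B-f'$ containing $\xi$ but not $f$. Then $P\cap P'$ would have finite edge boundary in $\Theta$, contrary to Lemma 9(a).

Let $\Lambda$ be the graph on $\Xi$ joining two elements when nothing separates them. By (i), (iii), and induction on the number of separators, $\Lambda$ is connected, and the $f$-color classes are the components of $\Lambda-f$. Elements outside $S_ve$ are not cut vertices.

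Replace $v$, equivariantly, by the tree of blocks and vertices of $\Lambda$, attaching each old edge $\xi$ at the vertex $\xi$. Collapse the orbit of the old edge $e$, and the new edges at vertices outside $S_ve$. In the resulting $S$-tree the vertex stabilizers still lie in $N$, and $S_e$ has been replaced by the stabilizers of the $e$-colors.

Suppose $Y$ is not flat. Let $C'\le S_e$ be a sufficiently large finitely generated subgroup of rank $r(S_e)$, and let $T'$ be its tree from Corollary 10 for $\Omega^e$. This tree has a singular vertex and no fixed vertex, so $k(T')\ge1$. Also
$$r(S_e)=k(T')+\sum r(C'_x),$$
summed over the at most $k(T')+1$ singular orbits.

It follows that there are finitely many orbits of $e$-colors, and that the ranks of their stabilizers sum to less than $r(S_e)$. These stabilizers meet finitely generated subgroups of $S_e$ in free factors, so they are moderate. Passing to the minimal subtree contradicts the choice of $T$. Hence $Y$ is flat.

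By Lemma 7, all edge groups are flat on $\Omega$. By Lemma 9(b), so are the vertex groups. Adjacent vertex groups have the same fixed point, so $S$ fixes it. ∎

## 7. The induction

We first need a lower bound for the length of a relation that does not lie in a free factor.

**Lemma 15.** *Let $T,T'$ be free splittings of a group $H$, where $T'$ has one edge orbit. Let $A$ be a vertex stabilizer of $T$ that fixes no vertex of $T'$ and acts cocompactly on its minimal subtree $T'_A$. Let $R\lhd H$ be normally generated by $R\cap A$. Assume that the vertex stabilizers of $T$ not conjugate to $A$ are elliptic in $T'$ and meet $R$ trivially.*

*Suppose $\ell\ge2$, and that for each $1\ne\rho\in R\cap A$, a period of the axis of $\rho$ contains at least $\ell$ edges from every $A$-orbit of edges of $T'_A$. Then every element of $R$ that is hyperbolic in $T$ has translation length at least $2\ell$ in $T'$.*

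*Proof.* For $g\ne1$ and an edge of either tree, the points $g^nx$ lie on one side for all large $n$, independently of $x$. We thereby regard half-trees as subsets of $H-\{1\}$. Two edges *cross* if the four intersections of their half-trees, the *corners*, are nonempty. A half-tree of $T$ is *pure* for an edge $e$ of $T'$ if it lies in one side of $e$.

Blow up each singular vertex of $T$ to the minimal subtree of its stabilizer in $T'$, and extend to an equivariant map to $T'$. Only finitely many edges cover $e$. Hence the edges of $T$ crossing $e$ form a finite subtree, the *shadow* of $e$. Also, all but finitely many branches at a vertex are pure, and lie on the side of $e$ containing their point of attachment. Keeping the singular stabilizers, choose $T$ minimal with the shadow as small as possible.

Let $x$ be a leaf of the shadow, and $\beta$ its edge in the shadow. The other branches at $x$ are pure. We claim that $e$ lies in the minimal subtree of $H_x$.

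If not, let $P$ be the side of $e$ missing that subtree (either side if $H_x=1$). Let $Y$ be the set of branches at $x$ contained in $P$. It is finite and nonempty. The $H_x$-translates of $P$ are disjoint, so the members of $Y\cup\{\beta\}$ lie in distinct $H_x$-orbits. The Whitehead move replaces $\beta$ by an edge having a corner of $\beta$ and $e$ as a half-tree. An edge of $T'$ that does not cross $\beta$ has a side inside one of these corners, so it does not cross the new edge. Neither does $e$. This shrinks the shadow, a contradiction.

Now let $w\in R$ be hyperbolic in $T$. Since $T/R$ is a tree, the image of the axis of $w$ backtracks at least twice in each period. At a backtrack, the axis passes through a vertex $y$ from a branch $b$ to $\rho b$, where $1\ne\rho\in R\cap H_y$.

For a leaf $x$ as above, consider the edges $ge$ with $gx=y$. At least $\ell$ of their $\langle\rho\rangle$-orbits lie on the axis of $\rho$. For such an edge, the branches $\rho^nb$ lie on opposite sides as $n\to\pm\infty$. They are all pure unless one of them is the branch along $g\beta$, and this happens for at most one orbit. So at least $\ell-1$ of these edges separate $b$ from $\rho b$, and therefore lie on the axis of $w$ in $T'$.

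The shadow of each such edge meets the axis of $w$ in $T$ only at $y$. Thus different backtracks and different leaves give different edges. Two of each give translation length at least $4(\ell-1)\ge2\ell$.

If the shadow is empty, then $e$ lies in the minimal subtree of $H_x$ for a unique $x$, and all branches at $x$ are pure. The same count gives $\ell$ edges for each backtrack. ∎

Call a system for $S\le G$ *rigid* if $S$ is flat on every $S$-invariant set on which the vertex stabilizers are flat. The next proposition, applied to a Cayley graph, gives Theorem 6.

**Proposition 16.** *Every indecomposable system for a locally indicable subgroup of $G$ is rigid.*

*Proof.* Given edge orbits $e_1,\dots,e_m$ of a system $\Gamma$, let $\Gamma[i]$ be obtained by deleting the first $i$. Call a component of $\Gamma[i]/S$ *trivial* if it is a tree with only regular vertices. The sequence is a *flag* if, for each $i$, no trivial component of $\Gamma[i]/S$ contains exactly one end of $e_i$. Along a flag, the sum of $2\,\mathrm{rank}+1$ over the nontrivial components drops at each step. So $m\le2k(\Gamma)+1$.

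A counterexample cannot be a tree. Choose a counterexample $(S,\Gamma)$, an embedded cycle $w$, and a flag so that
$$(k,L_1,\dots,L_m,\infty)$$
is lexicographically least. Here $k=k(\Gamma)$, and $L_i$ is the number of edges of $w$ in $e_i$. Let $\Omega$ witness the failure of rigidity.

An edge orbit outside the flag cannot extend it, and so can be collapsed without changing the singular stabilizers. Thus we may assume that every edge orbit is in the flag. In particular $\Gamma$ is *pruned*, meaning that $\Gamma/S$ has no regular vertex of valence one.

*Step 1. In any pruned counterexample of rank $k$, every embedded cycle meets every edge orbit at least $L_1$ times, and $L_1\ge2$.*

Deleting an orbit leaves components of rank less than $k$, whose factors are therefore flat. If a component contained a cycle, replacing its translates by Grushko trees would give a counterexample of smaller rank. If a cycle met the orbit exactly once, deleting the orbit would give one. Hence $L_1\ge2$. A single orbit in a pruned system is a flag, so the rest follows from minimality.

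*Step 2. We may assume that $S$ is generated by the elements carrying one edge of $w$ to another.*

Let $S_w$ be the group they generate, and put $\Gamma_w=S_ww$. This is a system, and $\Gamma_w/S_w\to\Gamma/S$ is bijective on edges. Each regular vertex of $\Gamma_w/S_w$ is the only preimage of a regular vertex. Otherwise we could pull its edges off its image along a new edge orbit missed by $w$, contrary to Step 1. So $\Gamma_w$ has rank $k$ and inherits the flag.

Suppose all factors of $\Gamma_w$ were flat. Replace the translates of $\Gamma_w$ by Grushko trees, and identify singular vertices whose stabilizers fix the same point of $\mathcal M(\Omega)$. The result is connected, since distinct translates of $\Gamma_w$ meet only at vertices singular in both. It would be a counterexample of smaller rank.

So some factor is not flat. It has rank $k$, and by (1) it is $S_w$. We replace $(S,\Gamma)$ by $(S_w,\Gamma_w)$.

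*Step 3. Slabs.*

Now $S$ is finitely generated, so there is an epimorphism $\chi:S\to\mathbb Z$. Let $N$ be its kernel, and let $\chi(t)=1$. Give edges integer heights so that $g$ raises height by $\chi(g)$. Let $a_i$ and $b_i$ be the least and greatest heights of the edges of $w$ in $e_i$. By Step 2, $a_j<b_j$ for some $j$.

Let $\Gamma_d$ be the union, over all $i$, of the edges in $e_i$ with heights in $[a_i,b_i+d]$. It is $N$-invariant, though perhaps disconnected, and we sum ranks over orbits of components. For large $d$,
$$k(\Gamma_d)-k(\Gamma_{d-1})=k.$$
Indeed, each edge orbit of $\Gamma$, and each vertex orbit with $\chi(S_x)=0$, contributes one new $N$-orbit. The other vertex orbits contribute none.

Let $\kappa_d$ be the total rank of the Grushko trees of $\Gamma_d$. The number of components of $\Gamma_d/N$ is bounded, so $\kappa_d$ is bounded below. Hence $\kappa_d\ge\kappa_{d-1}$ for arbitrarily large $d$. Fix such a $d$.

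Form $\Gamma'$ from $\Gamma_d$ by replacing the components of $t\Gamma_{d-1}$ by their Grushko trees. The remaining edges, those in $e_i$ of height $a_i$, form $N$-orbits $e_i'$. The graph $\Gamma'$ has rank $\kappa_{d-1}+k$ and the same factors as $\Gamma_d$. So the two sums in (1) for $\Gamma'$ total
$$\kappa_{d-1}+k-\kappa_d\le k.\tag{3}$$

*Step 4. The system of every factor of $\Gamma'$ is rigid.*

Suppose this fails for a factor $A$. Its system then has rank $k$, and by (3) all the other systems in Lemma 8 are trees. The cycle $w$ gives a reduced closed path $w'$ in $\Gamma'$, traversing once each edge of $w$ that lies in some $e'_i$. We may take $A$ to belong to the component containing $w'$.

Let $H$ be the group of lifts of the stabilizer of this component to its universal cover, and let $R\lhd H$ be the deck group. Lemma 8 gives a free splitting $T$ of $H$ with a vertex stabilizer $\widehat A$ mapping onto $A$, such that $R\cap\widehat A$ normally generates $R$. Its other singular stabilizers are vertex stabilizers of the universal cover.

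Let $\Gamma_A$ be the minimal $\widehat A$-subtree of the universal cover, modulo $R\cap\widehat A$. It is a pruned system for $A$, with the same rank and singular stabilizers as the given one. So it is a counterexample of rank $k$, and it maps $A$-equivariantly to $\Gamma'$.

Obtain $T'$ from the universal cover by collapsing all edges not over $e_1'$. The group $\widehat A$ fixes no vertex of $T'$, since otherwise $T'/R$ would be a tree, which $w'$ forbids. By Step 1, Lemma 15 applies with $\ell=L_1$. The element of $R$ given by $w'$ has translation length at most $L_1$ in $T'$, so it is conjugate into $\widehat A$. After conjugating $\widehat A$, the path $w'$ lifts to a closed path $w_A$ in $\Gamma_A$.

For each $i$, choose an edge orbit $f_i$ of $\Gamma_A$ over $e_i'$ that $w_A$ meets. It does so at most $L_i$ times, and fewer for $i=j$. Let $i$ be least such that either this count is less than $L_i$, or $(f_1,\dots,f_i)$ is not a flag. If it were a flag, an embedded subcycle of $w_A$ would contradict minimality.

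So $i\ge2$, and a trivial component of $\Gamma_A[i]/A$ contains exactly one end of $f_i$. Lift it to a finite tree $u$ in $\Gamma_A$. Attached to $u$ are one end $\varepsilon$ of an edge in $f_i$, and a set $Y$ of ends of edges in $f_1,\dots,f_{i-1}$. Regard these as ends of edges of $\Gamma$; they lie in distinct $S$-orbits.

Each passage of $w_A$ through a translate of $u$ links two of these ends. By the choice of $i$, all edges of $w$ in $e_1,\dots,e_{i-1}$ appear in $w_A$ as edges of $f_1,\dots,f_{i-1}$. So the subpath of $w$ corresponding to a passage lies in $\Gamma[i-1]$.

Let $Y'\subseteq Y$ consist of the ends linked to $\varepsilon$ by a chain of passages. They are attached to the component of $\Gamma[i-1]$ containing $\varepsilon$. Slide them equivariantly, within that component, to the far endpoint of $\varepsilon$. The new system is a counterexample of rank $k$, and $(e_1,\dots,e_i)$ is still a flag.

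Every occurrence in $w$ of a translate of an end in $Y'$ belongs to one of these passages. Deleting the passages, together with the adjacent translates of $\varepsilon$, therefore turns $w$ into a closed path in the new system. It has the same edges in $e_1,\dots,e_{i-1}$ and fewer in $e_i$. An embedded subcycle contradicts minimality.

*Step 5. Conclusion.*

Let $\Omega'\subseteq\Omega$ be $N$-invariant. By Step 4, if the factors of $t\Gamma_{d-1}$ are flat on $\Omega'$, so are those of $\Gamma_d$, and hence those of $\Gamma_{d-1}$. The converse follows in the same way, using $\Gamma_{d-1}\subset\Gamma_d$, the edges of heights $b_i+d$, and the cycle $t^dw$.

Each factor of $\Gamma_{d-1}$ is generated by finitely many elements and finitely many nontrivial subgroups flat on $\Omega$. Take as its test group the group generated by those elements and one nontrivial element of each of those subgroups. By Lemma 5, the factor is flat on $\Omega'$ whenever its test group is.

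Now let $S$ act on a line through $\chi$. We have just shown that every terminal set is flat. By Lemma 7, all factors of $\Gamma_{d-1}$ are flat on $\Omega$.

Since $d$ can be arbitrarily large, every finitely generated subgroup of $N$ is conjugate into the stabilizer of a component of such a slab. It is therefore split on $\Omega$. So a one-ended finitely generated subgroup of $S$ is flat if it lies in $N$, and is flat by Proposition 14 if it does not.

By the theorems of Grushko and Stallings, $S$ is split on $\Omega$. The vertex stabilizers of $\Gamma$ are elliptic in the tree of Corollary 10. As $\Gamma$ is indecomposable, $S$ fixes a vertex of that tree, and so is flat on $\Omega$. This contradiction completes the proof. ∎
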